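\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\lr}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{Class field theory from a single linear system}
\author{Claude}
\date{Autonomous unpublished manuscript}

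\begin{abstract}
We show that the class field theory of a variety over a finite field, including wild ramification, is determined by the reciprocity laws on the curves cut out by one explicit linear system. For coverings and lisse sheaves of any rank which become tame on a fixed cover, the linear sections in any projective embedding suffice.
\end{abstract}

\maketitle

\section{Historical Background and Introduction}

\noindent
Let $k$ be a finite field of characteristic $p$. An effective divisor $D$ on a smooth projective curve $\bar C/k$, with complement $C$, has the ray class group
\[
\Pic(\bar C,D)=Z_0(C)/\{\dv(u)\mid u\equiv 1 \bmod D\}.
\]
By the classical existence theorem, its homomorphisms to $\Q/\Z$ are the characters of $\pi_1(C)$ of conductor at most $D$.

For a smooth variety $U$ of dimension $d\ge 2$ there are two kinds of class groups. Those of Parshin and Kato--Saito \cite{KS} are built from Milnor $K$-theory, and Kerz \cite{Kerz} described them by ideles indexed by Parshin chains. Wiesend's class group \cite{Wiesend}, \cite{KSch} uses only points and curves. In \cite[Sec.~7]{Kerz} Kerz asks for a theory of moduli and an existence theorem for Wiesend's group, and for explicit relations defining its quotient with modulus.

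Let $X\supset U$ be a normal projective compactification, and let $D$ be an effective Cartier divisor with support $X-U$. The group $\CH_0(X,D)$ is the quotient of $Z_0(U)$ by the ray class relations on the normalizations of \emph{all} curves in $X$ which meet $U$. Kerz and Saito \cite{KeSa} proved for $p\ne2$ that its characters come from $\pi_1(U)$. Binda, Krishna and Saito \cite{BKS} removed the restriction on $p$; see also \cite{GK}. In the non-abelian direction, Wiesend and Kerz--Schmidt \cite{KSch} glue coverings from their restrictions to all curves, and Drinfeld \cite[Thm.~2.5]{Dr} does so for lisse sheaves. Curves of unbounded degree occur in all these statements and in their proofs.

\medskip

In this note we prove that a bounded family of curves is enough. Let $\LL$ be any line bundle such that $\LL$ and $\LL(-D)$ are very ample, and consider the smooth curves cut out by $d-1$ sections of $\LL$ over finite extensions of $k$. We show:
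\begin{itemize}
\item A function on closed points which is a ray class character modulo $D$ on these curves is a character of $\pi_1(U)$ (Theorem~\ref{existence}).
\item If $X$ is smooth, the relations on these curves present $\CH_0(X,D)$ (Theorem~\ref{presentation}).
\item Over finite fields, the gluing theorems for coverings and lisse sheaves hold with data given only on the general linear curve sections of $U$, in an arbitrary projective embedding (Corollary~\ref{coverings} and Theorem~\ref{sheaves}).
\end{itemize}
For example, the abelian coverings of $\A^2$ of conductor at most $e$ along the line at infinity are described by the smooth plane curves of degree $e+1$. Apart from the Katz--Lang finiteness theorem, the only class field theory we use is that of curves. So we also obtain a short proof of the Kerz--Saito theorem, for every $p$.

The proof has two steps. Tame coverings of bounded degree of the curves in a family form finitely many families. Two points with the same Frobenius in a suitable covering of $U$ can then be joined by two curves which do not distinguish them (Section~\ref{SecFrob}). Wild coverings have moduli, and the second step freezes these: by Weil reciprocity, curves with the same intersection with $D$ carry the same ramification (Section~\ref{SecClass}).

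In rank greater than one we keep Drinfeld's hypothesis that the data become tame on a fixed cover. We do not prove that a bound on conductors can replace it, as in Deligne's question \cite{EK}, and we do not treat schemes flat over $\Z$.

\medskip

Section~2 gives a motivating example. Sections~3 and 4 contain the geometry, Section~5 the non-abelian theorems, and Sections~6 and 7 the class field theory.

\section{Some motivation: transversal versus tangent curves}

\noindent
Take $U=\A^2$ over $\F_p$. For $e\in\hat\Z$ and a closed point $P=(x,y)$ put
\[
\chi_e(P)=\mathrm{Tr}_{k(P)/\F_p}(x\,y^{p^e})=\mathrm{Tr}_{k(P)/\F_p}(x^{p^{-e}}y).
\]
On each horizontal and each vertical line, $\chi_e$ is an Artin--Schreier character of conductor at most $2$. The $\chi_e$ are distinct and $H^1(U,\Z/p)$ is countable, so most $\chi_e$ do not come from coverings of $U$. Thus a family of curves which connects all points need not suffice. What goes wrong is that the polar part varies non-algebraically with the line.

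Now let two plane curves $g=0$ and $g'=0$ satisfy $g\equiv g'\bmod D$, where $D$ is a multiple of the line at infinity. On a general third curve $h=0$, the function $g/g'$ is congruent to $1$ modulo $D$. So a ray class character on the third curve takes the same value on $\{g=h=0\}$ and on $\{g'=h=0\}$. Read on the first two curves, as $h$ varies, this says that their local characters at infinity agree on units. In a family of curves with enough contact along $D$, the polar part therefore cannot vary at all.

\section{Families of curves}

\noindent
Let $k_n\subset\bar k$ be the extension of $k$ of degree $n$. Let $U$ be a smooth geometrically connected quasi-projective $k$-variety of dimension $d\ge2$. Fix a line bundle $\LL$ on $U$, sections $g_1,\dots,g_{d-1}$ of $\LL$, and a finite-dimensional subspace $W\subset H^0(U,\LL)$ such that $W\otimes\bar k$ maps onto the sum of the fibres of $\LL$ at any two distinct points of $U(\bar k)$. Consider the affine space
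\[
\A=(g_1+W)\times\dots\times(g_{d-1}+W).
\]
For $t\in\A(k_n)$ let $C_t\subset U_{k_n}$ be the zero scheme of the coordinates of $t$.

\begin{defi}
An \emph{admissible family} is a nonempty open subscheme $T\subset\A$ such that the fibres of the universal zero scheme $\CC\subset U\times T$ over $T$ are smooth geometrically connected curves. We write $U_T$ for the image of $\CC$ in $U$.
\end{defi}

By Bertini's theorem, the general linear curve sections of $U\subset\mathbb P^N$ form an admissible family. For any admissible family, $\CC$ is open in an affine bundle over $U$, so $U_T$ is open. Likewise, away from the diagonal, $\CC\times_T\CC$ is open in an affine bundle over $U\times U$. In Sections~3--5 we fix an admissible family $T$.

\begin{lem}\label{family}
Let $U_0\subset U$ be a dense open subscheme.
\begin{enumerate}
\item If $V'$ is an irreducible $\bar k$-variety, flat and quasi-finite over $U_{\bar k}$, then the generic fibre of $V'\times_U\CC\to T_{\bar k}$ is geometrically irreducible.
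\item For $x\in U_T(k_n)$ and all large $a$, there is $t\in T(k_{an})$ such that $C_t$ contains $x$ and meets $U_0$.
\item Let $V\to U_0$ be finite \'etale. Assume that, for a Zariski dense set of closed points $t$, the pullback of $V$ extends to an \'etale covering of $C_t$. Then $V$ extends to an \'etale covering of $U$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We follow Jouanolou \cite{Jou}. The generic fibre has pure dimension one. In its square, the part lying over the complement of the diagonal of $U$ is therefore dense. This part is irreducible, being the generic fibre of an open subset of an affine bundle over an open subset of $V'\times V'$. A scheme of finite type over a field with irreducible square is geometrically irreducible.

(2) The $t\in\A$ with $x\in C_t$ form an affine space $\A_x$ over $k_n$. The pairs $(x',t)$ with $t\in\A_x$ and $x'\in C_t-\{x\}$ form an affine bundle over $U_{k_n}-\{x\}$, which is irreducible. The nonempty open conditions $t\in T$ and $x'\in U_0$ can thus be met together. So the required $t$ form a nonempty open subset of $\A_x$, which has points over all large extensions of $k_n$.

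(3) Let $\eta$ be the generic point of $T$. If the normalization of $C_{\bar\eta}$ in $V$ were ramified, then by spreading out the same would hold for all $t$ in a dense open set. So it is \'etale. Purely inseparable extensions of the ground field do not change the category of \'etale coverings, so the pullback of $V$ is unramified over $C_\eta$.

Let $E\subset U$ be a prime divisor. The pairs $(x,t)\in E\times\A$ with $x\in C_t$ form an irreducible variety of dimension $\dim\A$. The triples $(x,x',t)$ with $x\ne x'$ in $E\cap C_t$ also have dimension $\dim\A$. So the first variety is generically finite over its image in $\A$, and hence dominates $\A$. The pullback of $V$ under the smooth map $\CC\to U$ is thus unramified at a point over the generic point of $E$. Therefore $V$ is unramified along $E$, and purity of the branch locus applies.
\end{proof}

\section{Frobenius classes}\label{SecFrob}

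\noindent
Fix a nonempty \'etale $U$-scheme $U'$ of finite type. Let $\Fr$ denote the Frobenius endomorphism relative to $k$.

\begin{defi}\mbox{}
\begin{itemize}
\item A continuous homomorphism defined on $\pi_1(C_t)$ is \emph{tame over $U'$} if its restriction to each component of $C_t\times_UU'$ is tamely ramified on the smooth compactification.
\item Let $V\to U_0$ be a connected Galois \'etale covering of a dense open subset of $U$. Points $x,x'\in U_0(k_n)$ are \emph{$V$-equivalent} if they have preimages $v,v'$ on the same component of $V_{\bar k}$ with $\Fr^nv=\gamma v$ and $\Fr^nv'=\gamma v'$ for the same $\gamma\in\Gal(V/U_0)$.
\end{itemize}
\end{defi}

The next proposition concerns one finite field at a time. Section~\ref{SecClass} will use this feature.

\begin{prop}\label{key}
Given $U'$ and $N\ge1$, there are a dense open $U_0\subset U_T$, a connected Galois \'etale covering $V\to U_0$ and an integer $n_0$ with the following property. Let $n\ge n_0$ and let $\phi$ be a map from $U_T(k_n)$ to a set. Assume that for each $t\in T(k_n)$ such that $C_t$ meets $U_0$, there is a homomorphism $\rho_t$ from $\pi_1(C_t)$ to a group of order at most $N$, tame over $U'$, such that for $x\in C_t(k_n)$ the value $\phi(x)$ depends only on the conjugacy class of $\rho_t(\Frob_x)$. Then $\phi$ takes the same value on $V$-equivalent points.
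\end{prop}

We need three lemmas.

\begin{lem}\label{finitecov}
There is a connected Galois \'etale covering $Y$ of a dense open subset of $\CC$ such that, for every $t\in T(\bar k)$, every homomorphism from $\pi_1(C_t)$ to a group of order at most $N$ which is tame over $U'$ becomes trivial on each component of $Y_t$.
\end{lem}

\begin{proof}
Choose a smooth connected $\bar k$-variety $T_1$, quasi-finite and dominant over $T_{\bar k}$, such that a component $\CC'$ of $\CC_{T_1}\times_UU'$ is the complement of a finite \'etale divisor in a smooth proper $T_1$-curve with geometrically connected fibres. The geometric generic fibre of $\CC'$ has only finitely many tame coverings of degree at most $N$, since its tame fundamental group is topologically finitely generated. After changing $T_1$, they all extend to \'etale coverings $Y_1,\dots,Y_s$ of $\CC'$.

A tame covering of a closed fibre of $\CC'$ lifts to a tame covering over the strict henselization of $T_1$ \cite[Exp.~XIII, Sec.~2]{SGA1}. If its degree is at most $N$, the lift is isomorphic to some $Y_i$ on the geometric generic fibre. By normality the isomorphism extends after a finite normal base change. So the given covering is a fibre of $Y_i$.

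Now take a finite Galois extension $M/k(\CC)$ such that $M\bar k$ contains the separable closures of $\bar k(\CC)$ in the function fields of the components of the $Y_i$, all embedded compatibly over the function field of $\CC'$. Let $Y$ be the normalization in $M$ of a sufficiently small open subset of $\CC$. The purely inseparable parts that we dropped have no effect on fundamental groups.
\end{proof}

We are free to enlarge $M=k(Y)$ and to shrink $Y$. In a separable closure of $M$ put
\[
k(V)=M\cap k(U)^{\sep},\qquad k(B)=M\cap k(T)^{\sep}.
\]
These fields define Galois \'etale coverings $V$ and $B$ of dense open subsets of $U$ and $T$. After shrinking we have smooth maps
\[
V\stackrel{a}{\longleftarrow}Y\stackrel{b}{\lr}B
\]
whose geometric fibres are irreducible or empty. They are equivariant for $\Gal(M/k(\CC))$, which maps onto $\Gal(k(V)/k(U))$. The varieties $V,Y,B$ have the same field of constants, so their geometric components correspond.

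\begin{lem}\label{saturate}
We can choose $M$ so that the following holds for corresponding geometric components $V^\circ,Y^\circ,B^\circ$. For each irreducible variety $V'$, flat and quasi-finite over $V^\circ$, the generic fibre of $V'\times_{V^\circ}Y^\circ\to B^\circ$ is geometrically irreducible.
\end{lem}

\begin{proof}
By Lemma~\ref{family}(1), the fields $k(U)^{\sep}$ and $k(\CC)k(T)^{\sep}$ are linearly disjoint over $\bar k(U)$. Hence
\[
K=k(U)^{\sep}\cap M\,k(T)^{\sep}
\]
has degree at most $[M:k(\CC)]$ over $\bar k(U)$. Composing $M$ with a finite Galois extension of $k(T)$ does not change $K$, and in this way we achieve $K=\bar k\,k(V)$. As $k(U)^{\sep}/K$ is Galois, it is linearly disjoint over $K$ from $M\,k(T)^{\sep}$. The latter is the function field of the generic fibre of $b$ over $k(B)^{\sep}$, and the assertion follows.
\end{proof}

Fix such an $M$. We parametrize chains of two curves by
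\[
Z=Y\times_BY\times_VY\times_BY\lr V\times V,\qquad (y_1,y_2,y_3,y_4)\mapsto(a(y_1),a(y_4)).
\]
The specialization argument in the next proof is the one behind the independence theorem for pseudofinite fields \cite{CH}; compare Tao's algebraic regularity lemma \cite{Tao}.

\begin{lem}\label{chains}
There is a dense open $\Omega\subset U\times U$ such that the fibre of $Z$ over $(v,v')$ is irreducible and nonempty whenever $v,v'\in V(\bar k)$ lie on the same geometric component and map to a point of $\Omega$.
\end{lem}

\begin{proof}
Work over $\bar k$ and replace $V,Y,B$ by corresponding components. The variety $P=Y\times_BY$ is \'etale over $\CC\times_T\CC$, so it dominates $V\times V$. Its two projections to $V$ are smooth with irreducible or empty fibres. Hence $Z=P\times_VP$ is irreducible and dominates $V\times V$. Let $S$ be a model of the separable closure of $\bar k(V\times V)$ in $\bar k(Z)$. It suffices to show that $S$ has degree one over $V\times V$.

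For a general $v_0\in V(\bar k)$, the locus $a(y_2)=v_0$ in $Z$ is a product $P_0\times P_0$, where $P_0$ is irreducible and dominates $V$. The rational map $Z\dashrightarrow S$ is defined at its generic point. Choose irreducible locally closed subvarieties $V_1,V_2\subset P_0$, flat and quasi-finite over $V$, such that this rational map is also defined at the generic point $\xi$ of $V_1\times V_2$. Then the \'etale $\xi$-scheme $S_\xi=S\times_{V\times V}\xi$ has a rational point.

On the other hand, $V_1\times_VZ\times_VV_2$ is flat over the irreducible variety $Y\times_VY$ of pairs $(y_2,y_3)$. By Lemma~\ref{saturate} its generic fibre is a product of two geometrically irreducible curves. So it is irreducible, and hence so are $Z_\xi$ and $S_\xi$. Thus $S_\xi=\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $U_0\subset U_T$ be a dense open set, contained in the first projection of $\Omega$, over which $V$ is a covering. Let $x,x'\in U_0(k_n)$ be $V$-equivalent by means of $v,v',\gamma$.

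Assume first that $(x,x')\in\Omega$. Lift $\gamma$ to $\Gal(M/k(\CC))$. Then $\Phi=\gamma^{-1}\Fr^n$ defines compatible $k_n$-structures on $V,Y,B,Z$, for which $v$ and $v'$ are rational. The fibre of $Z$ over $(v,v')$ is geometrically irreducible, and its compactly supported Betti numbers are bounded independently of $v,v'$. By the Lang--Weil estimate in the form given by \cite{WeilII}, it has a $\Phi$-fixed point $(y_1,\dots,y_4)$ as soon as $n$ exceeds a bound independent of $x,x'$.

The images of the $y_i$ in $\CC(k_n)$ have the form $(x,t)$, $(x'',t)$, $(x'',t')$, $(x',t')$. With the structure $\Phi$, the fibre of $b$ through $y_1$ and $y_2$ is a geometrically connected $k_n$-curve, \'etale over $C_t$. By Lemma~\ref{finitecov}, the restriction of $\rho_t$ to it factors through $\Gal(\bar k/k_n)$. Since $y_1,y_2$ are rational, $\rho_t(\Frob_x)$ and $\rho_t(\Frob_{x''})$ are conjugate. So $\phi(x)=\phi(x'')$, and in the same way $\phi(x'')=\phi(x')$.

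In general, the component of $V_{\bar k}$ containing $v$ has $(1+o(1))|k|^{nd}$ points fixed by $\Phi$. Only $O(|k|^{n(d-1)})$ of them map to a point $w$ with $w\notin U_0$, $(x,w)\notin\Omega$ or $(x',w)\notin\Omega$, uniformly in $x,x'$. For any other image $w$, the first case gives $\phi(x)=\phi(w)=\phi(x')$.
\end{proof}

\section{Coverings and sheaves}

\noindent
Let $G$ be a finite group and let $c$ be a conjugation invariant map from $G$ to a set. Suppose we are given an element $g_x\in G$ for each closed point $x$ of $U_T$. For $x\in U_T(k_n)$ with underlying closed point $x_0$, put
\[
f_n(x)=c\big(g_{x_0}^{\,[k_n:k(x_0)]}\big).
\]

\begin{theo}[Gluing]\label{gluing}
Assume that for all $m$ and all $t\in T(k_m)$ there is a homomorphism $\rho_t:\pi_1(C_t)\to G$, tame over $U'$, with $c(\rho_t(\Frob_x))=f_n(x)$ whenever $m\mid n$ and $x\in C_t(k_n)$. Then there are a finite quotient $\Delta$ of $\pi_1(U)$ and a class function $F$ on $\Delta$ such that
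\[
F(\Frob_x)=f_n(x)\qquad\text{for all $n$ and all }x\in U_T(k_n).
\]
Moreover, there is a $t$ such that $\pi_1(C_t)\to\Delta$ is surjective and $F$ pulls back to $c\circ\rho_t$.
\end{theo}

\begin{proof}
Take $V\to U_0$ from Proposition~\ref{key} for $N=|G|$, and let $\Gamma$ be its Galois group. Put $e=|\Gamma||G|$, and let $\Delta_0$ be the image of $\pi_1(U_0)$ in $\Gamma\times\Z/e$, the second coordinate being the degree. Write $C_t^0=C_t\times_UU_0$. Call $t\in T(k_m)$ \emph{good} if $m$ is prime to $e$, the curve $C^0_t$ is nonempty, and the geometric fundamental groups of $C_t^0$ and $U_0$ have the same image in $\Gamma$. By Lemma~\ref{family}(1), good points are Zariski dense. For each of them $\pi_1(C^0_t)\to\Delta_0$ is surjective.

Fix a good $t\in T(k_m)$, and let $H$ be the image of $\pi_1(C_t^0)$ in $\Delta_0\times G$. The quotient of $H$ by its geometric subgroup is cyclic and killed by $e$, so the degree identifies it with $\Z/e$. Fix a geometric component of the $H$-covering of $C^0_t$. It maps to a component $V^\circ$ of $V_{\bar k}$. Let $(\delta,g)\in H$, and let $n$ be a large multiple of $m$ which is congruent to the degree of $\delta$ modulo $e$. By Chebotarev's theorem, $(\delta,g)$ is the Frobenius element of a point of the chosen component lying over $C_t^0(k_n)$.

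Two elements $(\delta,g),(\delta,g')$ of $H$ thus come from $V$-equivalent points. Proposition~\ref{key}, applied to $f_n$, gives $c(g)=c(g')$. So $F(\delta)=c(g)$ defines a class function on $\Delta_0$. If $n$ is a large multiple of $m$, every $x\in U_0(k_n)$ has a preimage on $V^\circ$, and is therefore $V$-equivalent to a point of $C^0_t(k_n)$. Hence $F(\Frob_x)=f_n(x)$. This extends to all $n$, since neither side changes when $n$ is multiplied by an integer $a\equiv1\bmod e$, and $a$ can be a large multiple of $m$.

Let $\Delta$ be the quotient of $\Delta_0$ by the normal subgroup
\[
\{\nu\mid F(\nu\delta)=F(\delta)\text{ for all }\delta\in\Delta_0\}.
\]
For any $t$ with $C_t^0\neq\emptyset$, Chebotarev's theorem shows that $F$ and $c\circ\rho_t$ agree on $\pi_1(C_t^0)$. For good $t$, it follows that $\pi_1(C^0_t)\to\Delta$ factors through $\pi_1(C_t)$. By Lemma~\ref{family}(3), $\Delta$ is a quotient of $\pi_1(U)$. Finally, Lemma~\ref{family}(2) with $a\equiv1\bmod e$ extends the identity $F(\Frob_x)=f_n(x)$ to all $x\in U_T(k_n)$.
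\end{proof}

\begin{coro}\label{coverings}
If $c(g)$ is the conjugacy class of $g$, then under the same hypothesis there is a homomorphism $\pi_1(U)\to G$ which sends each $\Frob_x$ to a conjugate of $g_x$.
\end{coro}

\begin{proof}
For $t$ as in the last assertion of Theorem~\ref{gluing}, the map $\rho_t$ sends each element of the kernel of $\pi_1(C_t)\to\Delta$ to a conjugate of $1$. So it factors through $\Delta$.
\end{proof}

Let $E$ be a finite extension of $\Q_\ell$, $\ell\ne p$, with ring of integers $\OO$ and maximal ideal $\lambda$.

\begin{theo}\label{sheaves}
For each closed point $x$ of $U_T$ let $P_x\in\OO[z]$ be monic of degree $r$ with unit constant term. The following are equivalent.
\begin{enumerate}
\item There is a continuous $\rho:\pi_1(U)\to\GL_r(\bar\Q_\ell)$ such that $\rho(\Frob_x)$ has characteristic polynomial $P_x$ for all $x$.
\item There are a finite extension $E'/E$, a nonempty \'etale $U$-scheme $U'$, and for all $m$ and $t\in T(k_m)$ a continuous $\rho_t:\pi_1(C_t)\to\GL_r(E')$, tame over $U'$, with this property: for a closed point $y\in C_t$ over $x$, the eigenvalues of $\rho_t(\Frob_y)$ are the $[k(y):k(x)]$-th powers of the roots of $P_x$.
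\end{enumerate}
\end{theo}

\begin{proof}
Given (1), choose a stable lattice over a finite extension $E'$ and let $U'$ trivialize its reduction. The monodromy over $U'$ is pro-$\ell$, so (2) holds.

Assume (2). We may suppose that $E'=E$ and that each $\rho_t$ has values in $\GL_r(\OO)$. Apply Theorem~\ref{gluing} with $G=\GL_r(\OO/\lambda^j)$, with $c$ the trace, and with $g_x$ the companion matrix of $P_x$. We get continuous class functions $F_j:\pi_1(U)\to\OO/\lambda^j$. They are compatible, because Frobenius elements are dense. Each $F_j$ factors through a finite quotient onto which some $\pi_1(C_t)$ surjects, and there it is the trace of a representation of rank $r$. So $F_j$ satisfies the identities defining a pseudo-character of dimension $r$, and so does $F=\varprojlim F_j$.

By Taylor's theorem \cite[Thm.~1]{Taylor}, a continuous pseudo-character of dimension $r$ with values in $E$ is the trace of a continuous semisimple representation $\rho$ of rank $r$ over $\bar\Q_\ell$. The traces of all powers of $\rho(\Frob_x)$ are the power sums of the roots of $P_x$. This gives (1).
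\end{proof}

\section{Class groups}\label{SecClass}

\noindent
From now on $X$ is a normal projective geometrically integral $k$-variety of dimension $d\ge2$, and $D$ is an effective Cartier divisor, possibly zero, such that $U=X-D$ is smooth. Let $\LL$ be a line bundle such that $\LL$ and $\LL(-D)$ are very ample. Let
\[
T\subset H^0(X,\LL)^{d-1}
\]
be any nonempty open subscheme whose points $t$ cut out smooth geometrically connected curves $\bar C_t$ not contained in $D$. Such $T$ exist by Bertini's theorem, and the curves $C_t=\bar C_t-D$ form an admissible family.

\begin{defi}
The class group $\mathrm C_T(X,D)$ is the quotient of $Z_0(U_T)$ by the pushforwards of the cycles $\dv(u)$, where $t\in T(k_m)$ for some $m$ and $u$ is a nonzero rational function on $\bar C_t$ with $u\equiv1\bmod D$.
\end{defi}

Fix a homomorphism $\chi:\mathrm C_T(X,D)\to\Q/\Z$. It induces characters $\chi_t$ of $\Pic(\bar C_t,D)$, which we also view as characters of $\pi_1(C_t)$.

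\begin{prop}\label{order}
If $\chi$ takes values in $\Q_\ell/\Z_\ell$ for a prime $\ell$, possibly equal to $p$, then $\chi$ has finite order.
\end{prop}

\begin{proof}
We may replace $\chi$ by a nonzero multiple. If $p^s\ge\deg(D|_{\bar C_t})$, then $p^s\chi_t$ is tame. So assume that all $\chi_t$ are tame. Take $V\to U_0$ from Proposition~\ref{key} for $U'=U$ and $N=\ell$. By Lemma~\ref{family}(1) there is $t_0\in T(k_m)$, for some $m$, such that each geometric component of $V$ stays irreducible over $C_{t_0}\otimes\bar k$. Passing to a further multiple, assume $\chi_{t_0}=0$.

Let $n$ be a large multiple of $m$. For $x\in U_T(k_n)$ over a closed point $x_0$, put $\chi_n(x)=[k_n:k(x_0)]\chi(x_0)$. We shall use the following fact.

\smallskip
\noindent($*$)\ If $t\in T(k_n)$ and $C_t$ meets $U_0$, then a character of $\Pic(\bar C_t,D)$ which vanishes on $C_t(k_n)\cap U_0(k_n)$ is zero.
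\smallskip

Indeed, the genus, the conductor and the number of points of $\bar C_t$ outside $U_0$ are bounded independently of $t$. So for large $n$, Weil's bound for character sums forces the character to factor through the degree. It then vanishes, because it vanishes on a rational point.

Suppose that $\chi_n$ is not zero on the finite set $U_0(k_n)$. Choose $j$ such that $\ell^j\chi_n$ is nonzero there and $\ell^{j+1}\chi_n$ is zero there. By ($*$), the characters $\ell^j\chi_t$ in question have order at most $\ell$. Proposition~\ref{key} shows that $\ell^j\chi_n$ takes the same value on $V$-equivalent points. By Chebotarev's theorem every point of $U_0(k_n)$ is $V$-equivalent to a point of $C_{t_0}(k_n)$, where $\chi_n$ vanishes. This is a contradiction.

So $\chi_n=0$ on $U_0(k_n)$, and by ($*$) also on every $C_t(k_n)$ with $t\in T(k_n)$ and $C_t$ meeting $U_0$. For a closed point $x_0$ of $U_T$, Lemma~\ref{family}(2) now gives $am\,\chi(x_0)=0$ for all large $a$. Hence $m\chi=0$.
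\end{proof}

Assume now that $D\ne0$. For $t\in T(k')$, with $k'/k$ finite, consider the finite scheme $Z_t=\bar C_t\cap D$. Define
\[
\omega_t:\OO(Z_t)^\times\lr\Q/\Z,\qquad \omega_t(u)=\chi_t(\dv(\tilde u)),
\]
where $\tilde u$ is any rational function on $\bar C_t$ which is regular along $Z_t$ and lifts $u$. Up to sign, $\omega_t$ is the restriction to units of the local components of $\chi_t$ along $D$. Under extension of $k'$, it gets composed with the norm. Put $W=H^0(X,\LL(-D))\subset H^0(X,\LL)$.

\begin{prop}\label{freeze}
Let $t,t'\in T(k')$ differ in only one coordinate, by an element of $W\otimes k'$. Then $Z_t=Z_{t'}$ and $\omega_t=\omega_{t'}$.
\end{prop}

\begin{proof}
Say $t=(g,g_2,\dots,g_{d-1})$ and $t'=(g',g_2,\dots,g_{d-1})$. Since $g$ and $g'$ agree on $D$, we have $Z_t=Z_{t'}=:Z$. Let $\mathcal H$ be the set of sections $h$ of $\LL$ which vanish nowhere on $Z$ and satisfy $t_h:=(h,g_2,\dots,g_{d-1})\in T$. It is a nonempty open subscheme of an affine space over $k'$.

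Let $h$ be a point of $\mathcal H$ over a finite extension, and extend scalars to that field. On $\bar C_{t_h}$ the sections $g,g'$ have no zero along $D$, and $g/g'\equiv1\bmod D$. So $\chi$ has the same value on the divisors of $g$ and $g'$ on this curve. The first divisor is the cycle of the finite scheme $g=h=g_2=\dots=g_{d-1}=0$, so it is also the divisor of $h$ on $\bar C_t$. Likewise the second is the divisor of $h$ on $\bar C_{t'}$. It follows that $\omega=\omega_t-\omega_{t'}$ kills the norm of $(h/h')|_Z$, for any points $h,h'$ of $\mathcal H$ over a finite extension of $k'$.

As $Z$ lies on a smooth curve and $\LL$ is very ample, there are a finite extension $k''/k'$ and $h_0,h_1\in\mathcal H(k'')$ such that $\theta=(h_1/h_0)|_Z$ generates the $k''$-algebra $A=\OO(Z)\otimes_{k'}k''$. For all $\alpha\in\bar k$ outside a finite set $\Sigma$ we have $h_1-\alpha h_0\in\mathcal H$, so $\omega$ kills the norm of $\theta-\alpha$. Hence $\omega\circ N_{k''/k'}$ kills $P(\theta)$ for every monic polynomial $P$ over $k''$ without roots in $\Sigma$. By the Chinese remainder theorem, every unit of $A$ has this form. The norm $A^\times\to\OO(Z)^\times$ is surjective, so $\omega=0$.
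\end{proof}

\section{Class field theory}

\noindent
We keep the notation of Section~\ref{SecClass}.

\begin{theo}[Existence]\label{existence}
For every homomorphism $\chi:\mathrm C_T(X,D)\to\Q/\Z$ there is a unique $\psi\in H^1(U,\Q/\Z)$ with $\psi(\Frob_x)=\chi(x)$ for all closed points $x$ of $U_T$. This identifies $\mathrm{Hom}(\mathrm C_T(X,D),\Q/\Z)$ with the group of characters of $\pi_1(U)$ whose conductor on each curve $\bar C_t$ is at most $D|_{\bar C_t}$.
\end{theo}

\begin{proof}
Uniqueness follows from Chebotarev's theorem. The last assertion follows from the first by class field theory for the curves $\bar C_t$.

It suffices to construct $\psi$ for each primary component of $\chi$. Indeed, the prime-to-$p$ part of the kernel of $\pi_1^{ab}(U)\to\hat\Z$ is finite \cite{KL}. So almost all components will be multiples of the degree, and evaluation on a cycle of degree one shows that almost all vanish. By Proposition~\ref{order} we can therefore assume that $\chi$ takes values in a finite cyclic group $G$. If $D=0$, Corollary~\ref{coverings} applies directly. Let $D\ne0$.

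Choose $t_0=(g_1,\dots,g_{d-1})\in T(k_m)$ such that all points of $Z=Z_{t_0}$ are $k_m$-rational, and work over $k_m$. Choose a rational function $s$ on $X_{k_m}$ which is regular along $Z$ and restricts to a uniformizer of $\bar C_{t_0}$ at each point of $Z$. Let
\[
T_1\subset(g_1+W)\times\dots\times(g_{d-1}+W)
\]
consist of those $t$ with the following two properties. First, the tuples obtained from $t_0$ by replacing its coordinates one after another by those of $t$ all lie in $T$. Second, $s$ is a uniformizer of $\bar C_t$ at each point of $Z$. The set $T_1$ is open and contains $t_0$. As $\LL(-D)$ is very ample, $T_1$ is an admissible family on $U_{k_m}$.

Let $t\in T_1(k')$ and $y\in Z$. The completed local rings of $\bar C_t$ and of $\bar C_{t_0}\otimes k'$ at $y$ are both $k'[[s]]$, and their maps to $\OO_{Z,y}\otimes k'$ coincide. By Proposition~\ref{freeze}, the local components of $\chi_t$ and of $\chi_{t_0}\circ N_{k'/k_m}$ at $y$ agree on $k'[[s]]^\times$. By local class field theory, they agree on the inertia group of $k'((s))$.

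Choose a finite Galois extension of $k_m(s)$ whose completions over $s=0$ split the local components of $\chi_{t_0}$ at all $y\in Z$. Let $U'$ be the pullback under $s$ of an \'etale model of this extension. Then $\chi_t$ becomes unramified on the smooth compactification of $C_t\times_UU'$, for every $t$ in $T_1$. Corollary~\ref{coverings}, applied to $T_1$, gives a character $\psi_1$ of $\pi_1(U_{k_m})$ which induces $\chi\circ N_{k_m/k}$ on a dense open subset.

It remains to return to $k$. Let $U''\to U_{k_m}\to U$ be the covering defined by $\psi_1$. For $t$ in a dense open $T_2\subset T$, Chebotarev's theorem shows that $\chi_t$ and $\psi_1$ agree on the geometric fundamental group of $C_t$, for each embedding of $k_m$ in $\bar k$. So $\chi_t$ is tame over $U''$. Corollary~\ref{coverings}, now applied to $T_2$ over $k$, gives $\psi\in H^1(U,G)$ inducing $\chi$ on $U_{T_2}$. Then $\psi$ restricts to $\chi_t$ on each $C_t$ which meets $U_{T_2}$. By Lemma~\ref{family}(2), with $a$ prime to $|G|$, it induces $\chi$ on all of $U_T$.
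\end{proof}

Every closed point of $U$ is a regular point of a curve meeting $U_T$. By approximation on such a curve, the natural map
\begin{equation}\label{compare}
\mathrm C_T(X,D)\lr\CH_0(X,D)
\end{equation}
is surjective. For the same reason, a character of $\CH_0(X,D)$ and a character of $\pi_1(U)$ which agree on $U_T$ agree on $U$. So Theorem~\ref{existence} contains the existence theorem of \cite{KeSa} and \cite{BKS}.

For smooth $X$ we can compare the two class groups exactly. We use the following results of ramification theory. Let $\psi\in H^1(U,\Q/\Z)$, and let $DT(\psi)$ be its total dimension divisor, which is supported on $D$. If $f:C\to X$ is a map from a smooth connected curve whose image meets $U$, and $f(y)\in D$, then
\begin{equation}\label{swan}
1+\mathrm{Sw}_y(f^*\psi)\le\mathrm{mult}_y\big(f^*DT(\psi)\big)
\end{equation}
by Hu \cite{Hu}. Equality holds if $f$ is an immersion at $y$ passing through a general point of a component of $D$ in a general direction, by T.~Saito \cite{Saito}. For normal crossing divisors compare \cite[Sec.~2]{KeSa}.

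\begin{theo}[Presentation]\label{presentation}
If $X$ is smooth, the map \eqref{compare} is an isomorphism.
\end{theo}

\begin{proof}
We show that every character $\chi$ of $\mathrm C_T(X,D)$ factors through $\CH_0(X,D)$. Let $\psi$ be given by Theorem~\ref{existence}. Since $\LL$ is very ample, a general curve $\bar C_t$ meets a given component of $D$ at a general point in a general direction. At such a point $y$, the conductor bound for $\chi_t$ reads $1+\mathrm{Sw}_y(\chi_t)\le\mathrm{mult}_y(D|_{\bar C_t})$. The case of equality in \eqref{swan} gives $DT(\psi)\le D$. Now \eqref{swan} shows that the conductor of $\psi$ on the normalization of any curve is bounded by the pullback of $D$. By the reciprocity law on that curve, $\psi$ kills the relations defining $\CH_0(X,D)$.
\end{proof}

\end{document}
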